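\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}
\title[H\"older continuity in the optimal range]{Local H\"older continuity for energy integrals\\ in the optimal range of $p,q$-growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that scalar local minimizers of autonomous convex energy integrals with $p,q$-growth are locally H\"older continuous if $\frac1p-\frac1q\le\frac1{n-1}$. Beyond this bound they may be unbounded. The growth from below is imposed on $\xi\cdot Df-f$, and follows from the usual ellipticity condition. We need no doubling, smoothness or strict convexity. For large classes of integrands, with slow or with fast growth, bounded minimizers are continuous without any gap condition.
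\end{abstract}
\maketitle

\section{Prologue}

Let $\Omega\subset\mathbb R^n$ be open, $n\ge2$, and let $f:\mathbb R^n\to\mathbb R$ be convex. We study scalar local minimizers of
\begin{equation}\label{F}
F(u)=\int_\Omega f(Du)\,dx .
\end{equation}
If $f$ is comparable to $|\xi|^p$, $p>1$, they are H\"older continuous by De Giorgi's method \cite{GG}. If $f$ only lies between two different powers, that method no longer gives a decay of the oscillation. Regularity is then usually obtained by differentiating the Euler equation, under Marcellini's conditions
\begin{equation}\label{ell}
\nu|\xi|^{p-2}|\lambda|^2\le\sum_{i,j=1}^nf_{\xi_i\xi_j}(\xi)\lambda_i\lambda_j\le L|\xi|^{q-2}|\lambda|^2,\qquad |\xi|\ge t_0,\quad\lambda\in\mathbb R^n .
\end{equation}
A central question of the theory is how far $q$ may be from $p$.

The examples of Giaquinta \cite{Gia}, Marcellini \cite{M91} and Hong \cite{Ho} show that minimizers can be unbounded, unless
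\begin{equation}\label{gap}
\frac1p-\frac1q\le\frac1{n-1}.
\end{equation}
Hirsch and Sch\"affner \cite{HS} proved that \eqref{gap} is sufficient for local boundedness, for integrands with the doubling property $f(2\xi)\le C(1+f(\xi))$.

Further regularity is known in a smaller range. Marcellini \cite{M89,M91} obtained local Lipschitz continuity for $q/p<1+2/n$. Eleuteri, Marcellini, Mascolo and Perrotta \cite{EMMP} extended this to slow growth, down to $|\xi|\log|\xi|$ and below, without radial structure; their paper is the starting point of the present one, and \cite{EPT} is a recent development of it. Bella and Sch\"affner \cite{BS1,BS2} reached $q/p<1+2/(n-1)$, and bounded minimizers are Lipschitz continuous if $q<p+2$ \cite{BF}. As observed in \cite{BS2}, for $1<p<n-1$ these results together cover the range
\begin{equation}\label{known}
\frac qp<1+\max\Big\{\frac2{n-1},\ \min\Big\{\frac2p,\frac p{n-1-p}\Big\}\Big\}.
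\end{equation}
Larger gaps have been treated for special structures, such as the orthotropic one \cite{BB}, or under conditions on the domain and on the boundary values \cite{Cl,Bo}. If $p>n-1$ and $f$ is strictly convex, continuity also follows from the maximum principle and Morrey's inequality on spheres; see \cite{Man}. For $p<n-1$ and exponents between \eqref{known} and \eqref{gap}, we are not aware of a published proof that minimizers are even continuous.

We show that they are H\"older continuous in the whole range \eqref{gap}, endpoint included, in every dimension. Thus the threshold for H\"older continuity is the same as the threshold for boundedness. For instance, if $n=5$ and $p=3$, then \eqref{known} reads $q<5$. We obtain H\"older continuity for $q\le12$, and there are unbounded minimizers for every $q>12$. The proof does not differentiate the equation, and it uses only a first order consequence of \eqref{ell}.

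\section{Introduction and statement of the main results}\label{main}

We call $u\in W^{1,1}_{\rm loc}(\Omega)$ a \emph{local minimizer} of \eqref{F} if $f(Du)\in L^1_{\rm loc}(\Omega)$ and, for each open $\Omega'\Subset\Omega$, $u$ minimizes $\int_{\Omega'}f(Dv)\,dx$ in $u+W^{1,1}_0(\Omega')$. Subtracting an affine function from $f$ does not change the minimizers. Hence we always assume that
\begin{equation}\label{norm}
f:\mathbb R^n\to[0,+\infty)\ \text{ is convex and }\ f(0)=0 .
\end{equation}
We denote by $\partial f$ the subdifferential and by $f^*$ the polar function of $f$, so that
\[
f^*(\zeta)=\zeta\cdot\xi-f(\xi)\ge0\qquad\text{if }\zeta\in\partial f(\xi).
\]
We say that $f$ is \emph{superlinear} if $f(\xi)/|\xi|\to+\infty$ as $|\xi|\to\infty$. Below, $\nu$ and $L$ are positive constants and $1\le p\le q<\infty$.

\begin{theorem}[optimal range]\label{T1}
Assume that, for all $\xi\in\mathbb R^n$ and $\zeta\in\partial f(\xi)$,
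\begin{equation}\label{H}
f(\xi)\le L(1+|\xi|^q),\qquad \zeta\cdot\xi-f(\xi)\ge\nu|\xi|^p-L .
\end{equation}
If \eqref{gap} holds, every local minimizer of \eqref{F} belongs to $C^{0,\alpha}_{\rm loc}(\Omega)$, with $\alpha=\alpha(n,p,q)>0$.
\end{theorem}

The conclusion is false for every pair $1<p<q$ which violates \eqref{gap}; see Example \ref{sharp}. The case $p=1$ corresponds to growth $|\xi|\log|\xi|$ from below.

\begin{corollary}[$p,q$-ellipticity]\label{C1}
Let $f$ be of class $C^2$ for $|\xi|\ge t_0$ and satisfy \eqref{ell}, with $q>1$. If \eqref{gap} holds, every local minimizer of \eqref{F} is locally H\"older continuous.
\end{corollary}

Theorem \ref{T1} follows from a result on bounded minimizers. Its parameter $\theta$ limits the length of the radial segments on which $f$ is nearly affine.

\begin{theorem}[general growth]\label{T2}
Let $f$ be superlinear and let $\theta\ge0$. Assume that, for all $\xi\in\mathbb R^n$ and $\zeta\in\partial f(\xi)$,
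\begin{gather}
\nu|\xi|^p-L\le f(\xi)\le L(1+|\xi|^q),\label{growth}\\
f(\xi)\le L\big(1+\zeta\cdot\xi-f(\xi)\big)^{1+\theta},\label{flat}
\end{gather}
and that
\begin{equation}\label{cond}
q\,\theta\,(n-1-p)\le p .
\end{equation}
Then every locally bounded local minimizer $u$ belongs to $C^{0,\alpha}_{\rm loc}(\Omega)$, with $\alpha=\alpha(n,p,q,\theta)>0$. If $B_{5R}\Subset\Omega$, the H\"older seminorm of $u$ in the concentric ball $B_{R/2}$ is bounded in terms of $n,p,q,\theta,\nu,L,R$ and of the oscillation of $u$ in $B_{5R}$.
\end{theorem}

If \eqref{flat} holds for arbitrarily small $\theta$, no relation between $p$ and $q$ is required. At the other extreme, for $p>1$ condition \eqref{growth} always implies \eqref{flat} with some $\theta$. This gives a De Giorgi type theorem with no assumption besides convexity and growth.

\begin{corollary}[growth conditions only]\label{C2}
Let $f$ satisfy \eqref{growth} with $p>1$ and
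\begin{equation}\label{gap2}
\frac1p-\frac1q\le\frac1{n-1}\Big(1-\frac1q\Big).
\end{equation}
Then every local minimizer of \eqref{F} is locally H\"older continuous.
\end{corollary}

For $\theta=0$, \eqref{flat} is the $\nabla_2$ condition at infinity, and then the growth from above can be dropped.

\begin{theorem}[no growth from above]\label{T3}
Let $f$ be even and superlinear, and let \eqref{flat} hold with $\theta=0$. Then every locally bounded local minimizer of \eqref{F} is continuous.
\end{theorem}

We do not claim Lipschitz continuity in these ranges. Nor do we decide whether \eqref{gap2} can be replaced by \eqref{gap} in Corollary \ref{C2}.

The idea of the proofs is the following. Let $w_s^+$ and $w_s^-$ be the distances of $u$ from its two Hopf--Lax convolutions, with kernel $sf^*(\cdot/s)$. The map sending $x$ to a point where the first convolution is attained does not decrease volume, and it carries $\{w_s^+>k\}$ into $\{w_s^->k\}$. The map associated with the second convolution carries the latter set back into the former. Hence both maps are almost onto, and most points of these sets are contact points, where $f^*(Df(Du))\le1/s$. By minimality, the contact points also carry most of the energy of these sets. But their energy density is too low to produce an oscillation $k$ at a much finer scale. The two sets therefore shrink quickly as $s\to0$, and eventually they are empty.

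Estimating contact sets by the area formula is the Alexandrov--Bakelman--Pucci method, in the form due to Cabr\'e \cite{Ca} and Savin \cite{Sa}. Byun and Kim \cite{BK} use it with anisotropic paraboloids to prove a Harnack inequality, under a restriction on the exponents. The use of $f^*$ as a comparison function is due to Cellina \cite{Ce}, and the gain of one dimension by a choice of spheres follows \cite{BS1,HS}. The new step is to play the two contact maps against each other.

Section \ref{examples} contains examples. The transport lemma is in Section \ref{transport} and the a priori estimates are in Section \ref{apriori}. Section \ref{proofs} contains the approximation argument and the proofs of the above statements.

\section{Examples}\label{examples}

\begin{example}\label{sharp}
Write $\xi=(\xi',\xi_n)$ and let $f(\xi)=\frac1p|\xi'|^p+\frac1q|\xi_n|^q$, with $1<p<q$. Then \eqref{H} holds. If \eqref{gap} fails, by \cite[Theorem 6.1]{M91} there is $c>0$ such that
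\[
u(x)=c\,x_n^{\frac q{q-p}}\,|x'|^{-\frac p{q-p}}
\]
is a weak solution of the Euler equation in $\{x_n>0\}$ with locally finite energy, and hence a local minimizer. It is unbounded along the $x_n$ axis, so Theorem \ref{T1} is optimal. Since \eqref{flat} holds with $\theta=0$, boundedness cannot be omitted in Theorems \ref{T2} and \ref{T3}.
\end{example}

\begin{example}
Let $1<p<q$ and $f(\xi)=g(|\xi|)$, where $g(0)=g'(0)=0$ and
\[
g''(t)=t^{p-2}+t^{q-2}\sum_i\mathbf 1_{[t_i,2t_i]}(t),
\]
with $t_i\to\infty$ fast enough. Then \eqref{H} holds, while $g(2t_i)/g(t_i)\to\infty$. At $t=t_i^{q/p}$ we have $tg'-g\approx t_i^q$ and $g\approx t_i^{q-1+q/p}$, so \eqref{flat} fails for $\theta<\frac1p-\frac1q$. Thus the integrands of Theorem \ref{T1} need satisfy neither the doubling condition nor the $\nabla_2$ condition.
\end{example}

\begin{example}
Consider the functions as in \eqref{norm} which satisfy \eqref{flat} for every $\theta>0$, with $L$ depending on $\theta$. This class is closed under composition with linear maps. It is also closed under sums, because $\zeta\cdot\xi-f(\xi)$ is nonnegative and additive in $f$. It contains:
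\begin{itemize}
\item every power $G^b$, $b>1$, of a function $G$ as in \eqref{norm}, since then $\zeta\cdot\xi\ge bG^b$;
\item the slow growth models $|\xi|\log^a(1+|\xi|)$, $a>0$, and $|\xi|L_k(|\xi|)$, where $L_1(t)=\log(1+t)$ and $L_{k+1}=\log(1+L_k)$; compare \cite{EMMP}. Here $f$ and $\xi\cdot Df-f$ differ by logarithmic factors.
\end{itemize}
For all superlinear integrands of polynomial growth in this class, bounded minimizers are H\"older continuous in every dimension. One of them is
\[
f(\xi)=\sum_{i=1}^n|\xi_i|\log(1+|\xi_i|)+(\xi_1^2-\xi_2)_+^b,\qquad b>1,
\]
which is not doubling along the parabola $\xi_2=\xi_1^2$. In the same way, Theorem \ref{T3} applies to $G^b$ for every even coercive $G$, however fast it grows in some directions.
\end{example}

\section{Transport lemma}\label{transport}

In this section and in the next one, balls are centered at the origin and we assume, besides \eqref{norm}, that
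\begin{equation}\label{S}
\left\{
\begin{aligned}
&f\in C^\infty(\mathbb R^n),\quad D^2f\text{ is bounded and uniformly positive definite},\\
&u\in C^2(\overline B_3),\quad 0\le u\le1,\quad |\dv Df(Du)|\le\kappa\le1 .
\end{aligned}\right.
\end{equation}
No estimate will depend on the bounds for $D^2f$. The function $f^*$ is smooth, $f^*\ge f^*(0)=0$ and $Df^*=(Df)^{-1}$. We set
\[
\sigma=Df(Du),\qquad e=f(Du),\qquad e^*=f^*(\sigma),\qquad\text{so that}\quad\sigma\cdot Du=e+e^* .
\]
We say that the positive numbers $\varepsilon,\rho,\tau$ are \emph{admissible at the scale} $s\in(0,1]$ if, respectively,
\begin{equation}\label{adm}
\begin{gathered}
f(\xi)\le1/s\ \text{ for }|\xi|\le1/\varepsilon,\qquad f(\xi)\ge1/s\ \text{ for }|\xi|=1/\rho,\\
f(\xi)\le\tau\ \text{ whenever }f^*(Df(\xi))\le1/s .
\end{gathered}
\end{equation}
These three letters always denote numbers admissible at the scale $s$. Note that $\varepsilon$ remains admissible at all smaller scales. We have
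\begin{gather}
|\zeta|\le\varepsilon\big(f^*(\zeta)+1/s\big)\qquad\text{for all }\zeta\in\mathbb R^n,\label{eps}\\
sf^*(h/s)=\sup_\xi\{h\cdot\xi-sf(\xi)\}\le|h|/\rho\qquad\text{for }|h|\le\rho .\label{rho}
\end{gather}
For \eqref{eps}, take $\xi=\zeta/(\varepsilon|\zeta|)$ in the definition of $f^*$. For \eqref{rho}, observe that $sf(\xi)\ge\rho|\xi|$ when $|\xi|\ge1/\rho$.

For $s>0$ and $x,y\in\overline B_3$ define
\begin{gather*}
\Delta_s(x,y)=u(y)-u(x)-sf^*\Big(\frac{y-x}s\Big),\\
w_s^+(x)=\max_{y\in\overline B_3}\Delta_s(x,y),\qquad w_s^-(y)=\max_{x\in\overline B_3}\Delta_s(x,y),\qquad W_s=w_s^++w_s^- .
\end{gather*}
The functions $w_s^\pm$ take values in $[0,1]$ and are locally Lipschitz continuous in $(s,x)\in(0,\infty)\times\overline B_3$. They are nondecreasing in $s$ and tend to $0$ as $s\to0$. Replacing $u$ by $1-u$ and $f(\xi)$ by $f(-\xi)$ exchanges $w_s^+$ and $w_s^-$, and leaves $e$, $e^*$, $|\sigma|$ and \eqref{adm} unchanged. We refer to this as \emph{symmetry}.

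\begin{lemma}\label{geom}
Let $x,x'\in\overline B_3$. Then $W_s\ge\Delta_s(x,x')$ on the segment $[x,x']$. If $|x-x'|\le\rho$, then
\[
|u(x)-u(x')|\le W_s(x)+\frac{|x-x'|}\rho,\qquad W_{2s}(x')\ge W_s(x)-\frac{2|x-x'|}\rho .
\]
\end{lemma}

\begin{proof}
We have
\[
W_s(z)=\max_{y,y'\in\overline B_3}\Big\{u(y')-u(y)-sf^*\Big(\frac{y'-z}s\Big)-sf^*\Big(\frac{z-y}s\Big)\Big\}.
\]
For $z\in[x,x']$ take $y=x$, $y'=x'$ and use $f^*(t\zeta)\le tf^*(\zeta)$, $0\le t\le1$. This proves the first claim. The bound for $|u(x)-u(x')|$ follows from \eqref{rho} and the definition of $w_s^\pm(x)$. The last inequality follows from the formula for $W_s$, from \eqref{rho} and from $2sf^*(\frac{h+h'}{2s})\le sf^*(\frac hs)+sf^*(\frac{h'}s)$.
\end{proof}

\begin{lemma}[transport]\label{LT}
Let $\varepsilon<1/2$ and $T(y)=y-s\sigma(y)$. There is a compact set $\Gamma\subset B_3$ such that, for $y\in\Gamma$,
\begin{equation}\label{contact}
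e^*(y)\le1/s,\qquad s|\sigma(y)|\le2\varepsilon,\qquad w_s^+(Ty)=\Delta_s(Ty,y)\le w_s^-(y).
\end{equation}
Moreover, if $\phi\ge0$ is a Borel function vanishing outside $B_2$ and $G\ge0$ is continuous on $\mathbb R^n$, then
\begin{equation}\label{area}
\int\phi\,G(Du+Dw_s^+)\,dx\le(1+2\kappa)\int_\Gamma\phi(Ty)\,G(Du(y))\,dy .
\end{equation}
Finally, $\partial_tw_t^+=f(Du+Dw_t^+)$ a.e. in $(0,s)\times B_2$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the set of points $y$ which maximize $\Delta_s(x,\cdot)$ for some $x\in\overline B_2$. For such a pair put $\zeta=(y-x)/s$. Since $\Delta_s(x,y)\ge0$, we have $f^*(\zeta)\le1/s$. By \eqref{eps}, $|y-x|\le2\varepsilon$, so $y$ is an interior maximum point. Hence
\[
Du(y)=Df^*(\zeta),\qquad sD^2u(y)\le D^2f^*(\zeta)=H^{-1},\quad\text{where }H=D^2f(Du(y)).
\]
The first relation gives $\zeta=\sigma(y)$, that is, $x=Ty$. This proves \eqref{contact}. By the second relation, $DT(y)=I-sHD^2u(y)$ is similar to the nonnegative symmetric matrix $I-sH^{1/2}D^2u(y)H^{1/2}$. Its trace is $n-s\dv\sigma(y)\le n+\kappa$. By the arithmetic-geometric mean inequality,
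\[
0\le\det DT(y)\le(1+\kappa/n)^n\le1+2\kappa .
\]

Let $w_s^+$ be differentiable at $x\in B_2$ and let $y$ be a corresponding maximum point. The function $w_s^+-\Delta_s(\cdot,y)$ has a minimum at $x$, so $Du(x)+Dw_s^+(x)=Df^*(\zeta)=Du(y)$. The area formula now gives
\begin{align*}
\int\phi\,G(Du+Dw_s^+)\,dx&\le\int\phi(x)\sum_{y\in\Gamma\cap T^{-1}(x)}G(Du(y))\,dx\\
&=\int_\Gamma\phi(Ty)\,G(Du)\det DT\,dy,
\end{align*}
and \eqref{area} follows. In the same way, at a point of differentiability in $(s,x)$,
\[
\partial_sw_s^+(x)=\zeta\cdot Df^*(\zeta)-f^*(\zeta)=f(Du(y))=f(Du(x)+Dw_s^+(x)).
\]
This applies at every scale $t\le s$.
\end{proof}

\section{A priori estimates}\label{apriori}

We first bound the energy. Test the equation with $\varphi=(2\eta-u)_+$, where $\eta=\min\{1,3-|x|\}$. We obtain
\[
\int_{\{\varphi>0\}}(e+e^*)\,dx\le2\int_{\{\varphi>0\}}|\sigma|\,dx+2|B_3| .
\]
Since $2|\sigma|\le e^*+\max_{|\xi|\le2}f$ and $\varphi>0$ in $B_2$, it follows that
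\begin{equation}\label{M}
\int_{B_2}(1+e)\,dx\le M:=|B_3|\Big(3+\max_{|\xi|\le2}f\Big).
\end{equation}
For $k>0$ and $0<r\le2$ consider the sets
\[
A(s,k,r)=B_r\cap\big\{\max\{w_s^+,w_s^-\}>k\big\},\qquad A^*(s,k,r)=A(s,k,r)\cap\{e^*>1/s\}
\]
and, with the same arguments $(s,k,r)$, the quantities
\[
m=|A|,\quad m^*=|A^*|,\quad J=\int_Ae\,dx,\quad J^*=\int_{A^*}e\,dx,\quad E=\int_Ae^*dx .
\]
The set $A$ increases with $s$ and $r$ and decreases with $k$.

\begin{lemma}\label{L1}
Let $0<r<r'\le2$ and $\varepsilon\le(r'-r)/12$. There is a constant $C$, depending only on $r'-r$, such that
\begin{align}
m(s,3k,r)&\le6\,sk^{-1}J,\label{a}\\
E(s,2k,r)&\le C\big(k^{-1}J+s^{-1}m\big)+CM\kappa,\label{b}\\
m^*(s,2k,r)&\le C\varepsilon\,m+CM\kappa,\label{c}\\
J^*(s,2k,r)&\le C\int_A|\sigma|\,dx+Cs\int_{A\setminus A^*}|\sigma|\,e\,dx+CM\kappa,\label{d}
\end{align}
where the right hand sides are evaluated at $(s,k,r')$. If in addition $W_s<k$ on $\partial B_r$, then
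\begin{equation}\label{e}
J^*(s,2k,r)\le CM\kappa .
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi(t)=\min\{1,(t/k-1)_+\}$ and $\Psi(t)=\int_0^t\chi$, and write $\chi^\pm=\chi(w_s^\pm)$. Let $\eta\in C^1_c(B_{(r+r')/2})$ satisfy $0\le\eta\le1$ and $\eta=1$ in $B_r$. Let $\Lambda\ge0$ be an upper bound for $|D\eta|$ on the set $\{W_s>k\}$. We can always have $\Lambda=3/(r'-r)$. If $W_s<k$ on $\partial B_r$, we can have $\Lambda=0$, by letting $\eta$ vary only in a thin annulus.

\emph{Proof of \eqref{a}.} We have $\Psi(t)\ge k$ for $t\ge3k$. By Lemma \ref{LT} at the scales $t\le s$,
\[
k\,|B_r\cap\{w_s^+>3k\}|\le\int_{B_r}\Psi(w_s^+)\,dx=\int_0^s\!\!\int_{B_r}\chi(w_t^+)f(Du+Dw_t^+)\,dx\,dt\le3sJ .
\]
Indeed, by \eqref{contact}, the points $y$ which contribute to the right hand side of \eqref{area} lie in $B_{r'}$ and satisfy $w_s^-(y)\ge w_t^-(y)>k$. We add the symmetric inequality.

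\emph{Proof of \eqref{b}.} Test the equation with $\varphi=(2\eta\chi^+-u)_+$. The set $P=\{\varphi>0\}$ is contained in $A$ and contains $B_r\cap\{w_s^+>2k\}$. By convexity,
\begin{equation}\label{conv}
e+\sigma\cdot Dw_s^+\le f(Du+Dw_s^+).
\end{equation}
Therefore
\begin{align*}
\int_P(e+e^*)\,dx&\le2\int_P\sigma\cdot D(\eta\chi^+)\,dx+2M\kappa\\
&\le\frac2k\int_{\{w_s^+>k\}}\eta f(Du+Dw_s^+)\,dx+2\Lambda\int_P|\sigma|\,dx+2M\kappa .
\end{align*}
The first term on the right is at most $6J/k$, by Lemma \ref{LT}. By \eqref{eps} we have $2\Lambda|\sigma|\le\frac12(e^*+1/s)$. We absorb the term with $e^*$ and add the symmetric inequality.

\emph{Proof of \eqref{c}, \eqref{d} and \eqref{e}.} Let $y\in\Gamma$ and $(\eta\chi^+)(Ty)\ne0$. Then $y\in A\setminus A^*$, by \eqref{contact}. By Lemma \ref{geom}, $W_s>k$ on the segment $[Ty,y]$. Hence $\eta(Ty)\le\eta(y)+\Lambda s|\sigma(y)|$, and
\[
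(\eta\chi^+)(Ty)\le(\eta\chi^-)(y)+\Lambda s|\sigma(y)| .
\]
For $G=1$ and for $G=f$, we deduce from \eqref{area} and \eqref{M} that
\begin{equation}\label{key}
\int\eta\chi^+G(Du+Dw_s^+)\,dx\le\int_{A\setminus A^*}\big(\eta\chi^-+\Lambda s|\sigma|\big)G(Du)\,dx+2M\kappa .
\end{equation}
Take $G=1$ and add the symmetric inequality. The integral of $\eta(\chi^++\chi^-)$ over $A\setminus A^*$ cancels, and what remains is
\[
\int_{A^*}\eta(\chi^++\chi^-)\,dx\le4\Lambda\varepsilon\,m+4M\kappa .
\]
Since $\eta(\chi^++\chi^-)\ge1$ in $A(s,2k,r)$, this proves \eqref{c}.

Now take $G=f$. By \eqref{conv} and an integration by parts,
\begin{align*}
\int\eta\chi^+f(Du+Dw_s^+)\,dx&\ge\int\eta\chi^+e\,dx+\int\eta\,\sigma\cdot D\Psi(w_s^+)\,dx\\
&\ge\int\eta\chi^+e\,dx-\Lambda\int_A|\sigma|\,dx-M\kappa,
\end{align*}
because $0\le\Psi(w_s^+)\le1$ and $\Psi(w_s^+)=0$ where $w_s^+\le k$. Insert this in \eqref{key} and add the symmetric inequality. The same cancellation gives
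\[
\int_{A^*}\eta(\chi^++\chi^-)\,e\,dx\le2\Lambda\int_A|\sigma|\,dx+2\Lambda s\int_{A\setminus A^*}|\sigma|\,e\,dx+6M\kappa .
\]
This proves \eqref{d} and, when $\Lambda=0$, also \eqref{e}.
\end{proof}

By \eqref{eps}, the right hand side of \eqref{d} is at most $C\varepsilon(E+m/s+J)+CM\kappa$. We use \eqref{b} and \eqref{a} with two intermediate radii. For $k\le1$ and $\varepsilon\le(r'-r)/36$ we obtain
\begin{equation}\label{crude}
J^*(s,12k,r)\le C\varepsilon k^{-1}J(s,k,r')+CM\kappa .
\end{equation}
The next lemma transfers this gain to a finer scale.

\begin{lemma}\label{L2}
Let $N\in\mathbb N$, $0<r<r'\le2$ and $\varepsilon\le(r'-r)/(12N)$. If $0<t\le s$ and $\mu:=6t\tau/k\le1$, then
\[
J(t,3^Nk,r)\le M\mu^N+NJ^*(s,k,r').
\]
\end{lemma}

\begin{proof}
Let $r_i=r'-i(r'-r)/N$. The set $A(t,3^ik,r_i)$ is contained in $A(s,k,r')$. Each of its points either belongs to $A^*(s,k,r')$ or satisfies $e\le\tau$, by \eqref{adm}. Hence, by \eqref{a} at the scale $t$, for $1\le i\le N$,
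\begin{align*}
J(t,3^ik,r_i)&\le\tau\,m(t,3^ik,r_i)+J^*(s,k,r')\\
&\le\mu\,J(t,3^{i-1}k,r_{i-1})+J^*(s,k,r').
\end{align*}
We iterate and use \eqref{M}.
\end{proof}

\begin{lemma}\label{L3}
Let $k\le1$ and $k\rho\le1/8$.
\begin{itemize}
\item[(i)] If $m(2s,k,3/4)<|B_1|(k\rho)^n$, then $|u(x)-u(x')|\le5k$ for $x\in B_{1/2}$ and $|x-x'|\le k\rho$.
\item[(ii)] If $m(2s,k,3/2)<\frac18|B_1|(k\rho)^{n-1}$, then $W_s<4k$ on $\partial B_r$ for some $r\in[1,5/4]$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $W_s(x)\ge4k$. By Lemma \ref{geom}, in the open ball of center $x$ and radius $k\rho$ we have $W_{2s}>2k$, and so $\max\{w_{2s}^+,w_{2s}^-\}>k$. In case (i) this cannot happen for $x\in B_{1/2}$, and Lemma \ref{geom} gives the claim. If (ii) were false, there would be such a point on each sphere of radius $1+2ik\rho\le5/4$, $i=0,1,\dots$ The corresponding balls are disjoint and lie in $B_{3/2}$. Their number is at least $1/(8k\rho)$, which contradicts the assumption.
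\end{proof}

\section{Proofs of the results of Section \ref{main}}\label{proofs}

Since minimizers need not be unique, we approximate a given one by means of a penalization.

\begin{lemma}[approximation]\label{LA}
Let $f$ be superlinear and let $u$ be a local minimizer in $B_5$, with $0\le u\le1$. There are $f_j,u_j,\kappa_j$ satisfying \eqref{norm} and \eqref{S} such that $\kappa_j\to0$, $f_j\to f$ locally uniformly and $u_j\to u$ a.e. in $B_3$. Moreover, fix $s\in(0,1]$ and suppose that
\begin{gather*}
f(\xi)<1/s\ \text{ for }|\xi|\le1/\varepsilon,\qquad f(\xi)>1/s\ \text{ for }|\xi|=1/\rho,\\
f(\xi)<\tau\ \text{ whenever }\zeta\in\partial f(\xi)\text{ and }f^*(\zeta)\le1/s .
\end{gather*}
Then $\varepsilon,\rho,\tau$ are admissible for $f_j$ at the scale $s$, for all large $j$.
\end{lemma}

\begin{proof}
The functions
\[
g_j(\xi)=\Big(\inf_{z}\{f(z)+j|\xi-z|\}-\frac1j\Big)_+
\]
are convex and $j$-Lipschitz, vanish for $|\xi|\le j^{-2}$, and increase to $f$. By superlinearity,
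\begin{equation}\label{sup}
\text{for each $a>0$ there is $b>0$ such that }\ g_j(\xi)\ge a|\xi|-b\ \text{ for all }j\ge a .
\end{equation}
Let $\bar u_j$ be mollifications of $u$ with radii tending to $0$. Jensen's inequality gives $\limsup_j\int_{B_4}f(D\bar u_j)\,dx\le\int_{B_4}f(Du)\,dx$. Choose $\delta_j>0$ with $\delta_j(1+\int_{B_4}|D\bar u_j|^2dx)\to0$. Let $f_j$ be the sum of $\delta_j|\xi|^2$ and of the convolution of $g_j$ with an even mollifier of radius $j^{-2}$. Then $f_j$ has the required properties, and
\[
g_j\le f_j\le f+1/j+\delta_j|\xi|^2 .
\]

Fix $\kappa\in(0,1]$ and let $v_j$ be the minimizer of
\[
\int_{B_4}\Big\{f_j(Dv)+\frac\kappa2(v-\bar u_j)^2\Big\}\,dx\qquad\text{in }\bar u_j+W^{1,2}_0(B_4).
\]
By truncation, $0\le v_j\le1$. By the classical theory of uniformly elliptic problems \cite{Giu}, $v_j$ is smooth in $B_4$, and $|\dv Df_j(Dv_j)|=\kappa|v_j-\bar u_j|\le\kappa$. The upper limit of the minimum values is at most $\int_{B_4}f(Du)\,dx$. By \eqref{sup} the gradients $Dv_j$ are equi-integrable. Hence a subsequence converges, weakly in $W^{1,1}$ and strongly in $L^2$, to some $v\in u+W_0^{1,1}(B_4)$. By lower semicontinuity, for every $i$,
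\[
\int_{B_4}\Big\{g_i(Dv)+\frac\kappa2(v-u)^2\Big\}\,dx\le\int_{B_4}f(Du)\,dx .
\]
We let $i\to\infty$. The minimality of $u$ forces $v=u$. A diagonal argument, as $\kappa\to0$, gives the sequence $u_j$.

The admissibility of $\varepsilon$ and $\rho$ follows from the locally uniform convergence. If $\tau$ were not admissible along a subsequence, there would be $\xi_j$ and $\zeta_j=Df_j(\xi_j)$ with $f_j^*(\zeta_j)\le1/s$ and $f_j(\xi_j)>\tau$. The $\zeta_j$ are bounded by \eqref{eps}. The $\xi_j$ are bounded by \eqref{sup}, because $f_j(\xi_j)\le\zeta_j\cdot\xi_j$. A limit point $(\xi,\zeta)$ satisfies $\zeta\in\partial f(\xi)$, $\zeta\cdot\xi-f(\xi)\le1/s$ and $f(\xi)\ge\tau$, a contradiction.
\end{proof}

If $X$ is one of $m,m^*,J,J^*,E$, we denote by $\bar X$ the upper limit, as $j\to\infty$, of the quantity $X$ computed for $(f_j,u_j)$. All other parameters are fixed in this limit, so the terms containing $\kappa$ disappear from the estimates of Section \ref{apriori}.

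\begin{proof}[Proof of Theorem \ref{T2}]
After translating and dilating $x$ and $u$, which only changes $\nu$ and $L$, we are in the situation of Lemma \ref{LA}. Superlinearity gives $q>1$; let $q'=q/(q-1)$. By \eqref{growth} and \eqref{flat}, for each small $s$ and all large $j$ the numbers
\[
\varepsilon(s)=Cs^{1/q},\qquad\rho(s)=C^{-1}s^{1/p},\qquad\tau(s)=Cs^{-1-\theta}
\]
are admissible.

We write $X\preceq\beta$ if for every $\beta'<\beta$ there is $a_0>0$ with the following property: for all $a\in(0,a_0)$, $c>0$ and $r<2$,
\[
\bar X(s,cs^a,r)\le s^{\beta'}\qquad\text{for all sufficiently small }s .
\]
In proving such a relation we take $k=cs^a$. Constant factors and factors $1/k$ are then harmless, since $a_0$ may be decreased. We shall use finitely many such estimates. In each of them $a_0$ depends only on $n,p,q,\theta,\beta'$, and the smallness of $s$ depends on $f$ and $u$ only through the data listed in the theorem. By \eqref{M} we have $J\preceq0$.

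\emph{Step 1.} Assume that $J\preceq\beta$ for some $\beta\ge0$. From \eqref{a}, \eqref{b}, \eqref{c} and \eqref{crude} we get, in this order,
\begin{equation}\label{four}
m\preceq\beta+1,\qquad E\preceq\beta,\qquad m^*\preceq\beta+1+\frac1q,\qquad J^*\preceq\beta+\frac1q .
\end{equation}
To include the case of equality in \eqref{cond}, we improve the last relation to
\begin{equation}\label{better}
J^*\preceq\beta+\frac1q+\gamma(\beta),\qquad\text{where}\quad\gamma(\beta)=\frac\delta{qq'},\quad\delta=\frac1{2q(2+\beta)} .
\end{equation}
Let $s_0=s^{1-\delta}$ and $s_1=s^{1+\delta}$. We split the set $A=A(s,k,r')$ in \eqref{d} into two parts. Where $e^*\le1/s_0$, we have $|\sigma|\le Cs_0^{-1/q'}$, by \eqref{eps} at the scale $s_0$. The rest of $A$ is contained in $A^*(s_0,k,r')$. There we use $|\sigma|\le Cs_1^{1/q}(e^*+1/s_1)$ in the first integral of \eqref{d}, and $s|\sigma|\le Cs^{1/q}$ in the second. Omitting the arguments $k,r'$ on the right, we find
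\begin{align*}
\bar J^*(s,2k,r)\le C\Big\{&s_0^{-1/q'}\big(\bar m(s)+s\bar J(s)\big)+s_1^{1/q}\bar E(s)\\
&+s_1^{-1/q'}\bar m^*(s_0)+s^{1/q}\bar J^*(s_0)\Big\}.
\end{align*}
By \eqref{four}, the exponents of $s$ in these four terms exceed $\beta+1/q$ by
\[
\frac\delta{q'},\qquad\frac\delta q,\qquad\frac1q-\delta(2+\beta),\qquad\frac1q-\delta\Big(\beta+\frac1q\Big),
\]
respectively. Each of these numbers is at least $\gamma(\beta)$, and \eqref{better} follows.

\emph{Step 2.} Let $\theta'>\theta$. We apply Lemma \ref{L2} with $t=s^{1+\theta'}$ and $k=cs^a$, where $a<(\theta'-\theta)/2$. Then $\mu\le s^{(\theta'-\theta)/2}$ for small $s$, and we can choose $N$ so that $\mu^N\le s^{\beta+2}$. By \eqref{better}, and since $\theta'$ is arbitrarily close to $\theta$,
\[
J\preceq\frac{\beta+1/q+\gamma(\beta)}{1+\theta}=\beta+\frac{1/q-\theta\beta+\gamma(\beta)}{1+\theta}.
\]
Let $\beta_0=(n-1-p)/p$. Condition \eqref{cond} says that $\theta\beta_0\le1/q$. So, as long as $0\le\beta\le\beta_0$, the exponent increases by at least $\gamma(\beta_0)/(1+\theta)$. Starting from $\beta=0$, after finitely many steps we have $J\preceq\beta$ for some $\beta>\beta_0$. Consequently
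\begin{equation}\label{mfinal}
m\preceq\beta+1,\qquad\text{with}\quad\beta+1>\frac{n-1}p .
\end{equation}

\emph{Step 3.} By \eqref{mfinal} we can fix $a\in(0,1)$, depending only on $n,p,q,\theta$, such that for $k=s^a$ and all small $s$
\[
\bar m(2s,k,3/2)<\tfrac18|B_1|\,(k\rho(s))^{n-1}.
\]
For each large $j$, Lemma \ref{L3}(ii) gives a sphere of radius between $1$ and $5/4$ on which $W_s<4k$. Hence, by \eqref{e},
\[
\bar J^*(s,8k,1)=0 .
\]
Fix an integer $N>n(4+\theta)$, and put $t=s^{3+\theta}$ and $k'=8\cdot3^{N+1}k$. We apply Lemma \ref{L2} with $2t$ and $8k$ in place of $t$ and $k$; here $\mu\le s$ for small $s$. Together with \eqref{a}, it gives
\[
\bar m(2t,k',3/4)\le\bar J(2t,k'/3,7/8)\le Ms^N .
\]
On the other hand, $k'\rho(t)\ge s^{4+\theta}$ for small $s$. So Lemma \ref{L3}(i) applies to $u_j$ at the scale $t$, for large $j$. Let $x,x'\in B_{1/2}$ be points at which $u_j\to u$. For all small $s$ we obtain
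\[
|u(x)-u(x')|\le5k'=Cs^a\qquad\text{if }|x-x'|\le s^{4+\theta}.
\]
This is the required estimate, with $\alpha=a/(4+\theta)$.
\end{proof}

The next lemma is the theorem of Hirsch and Sch\"affner \cite{HS}. We repeat their argument, in order to check that for local minimizers the doubling condition is not needed.

\begin{lemma}\label{LB}
Under \eqref{growth} and \eqref{gap}, local minimizers are locally bounded.
\end{lemma}

\begin{proof}
We may assume that $q>p$ and $B_1\Subset\Omega$. Let $1/2\le r<r'\le1$, $v=(u-k)_+$ and $Y=\int_{B_{r'}}(v^p+|Dv|^p)\,dx$. Let $I$ be the set of radii $t\in(r,r')$ such that $\int_{\partial B_t}(v^p+|Dv|^p)\le2Y/(r'-r)$. Then $|I|\ge(r'-r)/2$. Put $\eta(x)=|I\cap(|x|,\infty)|/|I|$. By \eqref{gap}, $W^{1,p}(\partial B_t)$ embeds into $L^q(\partial B_t)$, so
\[
\int v^q|D\eta|^q\,dx\le C(r'-r)^{-q-q/p}\,Y^{q/p}.
\]
Where $v\eta>0$, the gradient of $u-\eta^qv$ is the convex combination $(1-\eta^q)Du+\eta^q(-qvD\eta/\eta)$. Minimality, convexity and \eqref{growth} give
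\[
\int_{\{u>k\}}\eta^qf(Du)\,dx\le L\int_{\{u>k\}}\big(\eta^q+q^qv^q|D\eta|^q\big)\,dx .
\]

Now let $k_i=K+1-2^{-i}$, $r_i=\frac12+2^{-i-1}$ and $Y_i=\|(u-k_i)_+\|^p_{W^{1,p}(B_{r_i})}$. With $n'=n/(n-1)$, the embedding of $W^{1,p}$ into $L^{pn'}$ yields
\[
\int_{B_{r_i}\cap\{u>k_{i+1}\}}\big(1+(u-k_{i+1})^p\big)\,dx\le C\,2^{ipn'}Y_i^{n'} .
\]
The three inequalities imply $Y_{i+1}\le C^{i+1}(Y_i^{q/p}+Y_i^{n'})$, with $C$ independent of $K$. Both exponents exceed $1$, and $Y_0\to0$ as $K\to\infty$. Hence $Y_i\to0$ for $K$ large, that is, $u\le K+1$ in $B_{1/2}$. The same argument applies to $-u$ and $f(-\xi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $|\omega|=1$ and $\psi(t)=f(t\omega)$. By \eqref{H}, for a.e. $t>0$,
\[
\Big(\frac{\psi(t)}t\Big)'=\frac{t\psi'(t)-\psi(t)}{t^2}\ge\nu t^{p-2}-Lt^{-2}.
\]
Integrating from $1$, we see that $f$ is superlinear and satisfies \eqref{growth}, with other constants. In particular $q>1$, and local minimizers are locally bounded by Lemma \ref{LB}. The bound from above on $f$ gives
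\begin{equation}\label{dual}
|\zeta|\le C(1+f^*(\zeta))^{1/q'} .
\end{equation}
If $\zeta\in\partial f(\xi)$, then $|\xi|\le C(1+f^*(\zeta))^{1/p}$ by \eqref{H}. Therefore
\[
f(\xi)\le|\zeta||\xi|\le C(1+f^*(\zeta))^{1+\frac1p-\frac1q},
\]
which is \eqref{flat} with $\theta=\frac1p-\frac1q$. For this value, \eqref{cond} reads $(q-p)(n-1-p)\le p^2$, that is, $(n-1)(q-p)\le pq$. This is exactly \eqref{gap}, and Theorem \ref{T2} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
With $\psi$ as above, for $t>t_0$ we have $\psi''\le Lt^{q-2}$ and $(t\psi'-\psi)'=t\psi''\ge\nu t^{p-1}$. Integration gives \eqref{H}, with other constants.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
Since \eqref{gap2} implies \eqref{gap}, Lemma \ref{LB} applies. For $\zeta\in\partial f(\xi)$ we have $\nu|\xi|^p-L\le f(\xi)\le|\zeta||\xi|$. Hence $f(\xi)\le C(1+|\zeta|)^{p/(p-1)}$. By \eqref{dual}, condition \eqref{flat} holds with $\theta=\frac{q-p}{q(p-1)}$. For this value, \eqref{cond} reads $(q-p)(n-1-p)\le p(p-1)$, which is equivalent to \eqref{gap2}.
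\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
It is enough to show that, for each $x_0\in\Omega$, the essential oscillation of $u$ is arbitrarily small in suitable neighborhoods of $x_0$. We may assume that $0\le u\le1$ near $x_0$.

For $\ell\ge1$, the set $\{f\le\ell\}$ is a symmetric convex body. By John's theorem \cite{Jo}, there is a symmetric positive definite matrix $S$ such that
\[
S\overline B_1\subset\{f\le\ell\}\subset\sqrt n\,S\overline B_1 .
\]
Since $f$ is finite, $\|S^{-1}\|\to0$ as $\ell\to\infty$. Given a large number $R$, we can therefore choose $\ell$ so that $\tilde u(x)=u(x_0+RS^{-1}x)$ is defined in $B_5$ and takes values in $[0,1]$. It is a local minimizer for $\tilde f(\xi)=f(S\xi/R)/(2\ell)$. This integrand satisfies \eqref{flat} with $\theta=0$ and the same $L$. Moreover $\tilde f\le1/2$ for $|\xi|\le R$, and $\tilde f\ge1/2$ for $|\xi|=\sqrt nR$. We apply Lemma \ref{LA} to $\tilde f$ and $\tilde u$. For every $s\in(0,1]$ and all large $j$, the numbers
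\[
\varepsilon=\frac1R,\qquad\rho(s)=\frac s{3\sqrt nR},\qquad\tau(s)=\frac{3L}s
\]
are admissible, and $M\le4|B_3|$.

Let $b=1/(8n)$ and $N=48n^2$. For $0\le i\le4n$ put
\[
s_i=R^{-ib},\quad k_i=(12\cdot3^N)^iR^{-b/2},\quad r_i=2-\frac i{4n},\quad Z_i=\bar J(s_i,k_i,r_i).
\]
From now on $C$ depends only on $n$ and $L$, and $R$ is large in terms of $n$ and $L$. We use Lemma \ref{L2} with $s=s_i$, $t=s_{i+1}$ and $k=12k_i$, so that $\mu\le CR^{-b/2}$. Together with \eqref{crude}, it gives
\[
Z_{i+1}\le CR^{-3n}+CR^{-1+b/2}Z_i,\qquad Z_0\le M .
\]
Hence $Z_{4n}\le CR^{-3n}$. Let $k=3k_{4n}$ and $2s=s_{4n}=R^{-1/2}$. By \eqref{a} we have $\bar m(2s,k,3/4)\le CR^{-3n}$, whereas $k\rho(s)\ge R^{-2}$. So Lemma \ref{L3}(i) applies for large $j$. It follows that the essential oscillation of $u$ in a neighborhood of $x_0$ is at most $5k\le CR^{-b/2}$. Since $R$ is arbitrarily large, the proof is complete.
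\end{proof}

\end{document}
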